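\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfv}{\mathfrak{v}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\tom}{\tilde\omega}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}

\begin{document}

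\title[Hard Lefschetz and the one-skeleton]{The hard Lefschetz theorem and the one-skeleton of $K$-contact and Hamiltonian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-to-global principle for the hard Lefschetz theorem. If the one-skeleton of a compact Hamiltonian torus manifold is K\"ahler, then the cohomology of the whole manifold has a Hodge decomposition and satisfies the hard Lefschetz theorem and the Hodge-Riemann relations. The fixed point set may have any dimension. The same holds for the basic cohomology of a $K$-contact manifold whose one-skeleton is Sasakian. When the fixed points, or the closed Reeb orbits, are isolated and no four weights at any of them are collinear, no integrability is needed at all. In this case we compute the number of closed Reeb orbits from the ordinary Betti numbers. We also obtain the hard Lefschetz theorem for all compact multiplicity-free Hamiltonian manifolds. The proof turns equivariant cohomology into a family of vector bundles on the Riemann sphere, to which a maximum principle applies.
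\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Torus actions and the hard Lefschetz theorem}
Let $(M,\alpha,g)$ be a compact connected $K$-contact manifold of dimension $2n+1$, with Reeb foliation $\F$. If $M$ is Sasakian, then the basic cohomology $H^\bullet(M,\F)$ behaves like the cohomology of a compact K\"ahler manifold (El Kacimi-Alaoui~\cite{EK}). In particular,
\[
[d\alpha]^{n-d}\colon H^{d}(M,\F)\longrightarrow H^{2n-d}(M,\F)
\]
is an isomorphism for $d\le n$. For general $K$-contact manifolds this fails (see~\cite{CDMY}).

The closure of the Reeb flow is a torus $T$, which we assume to have dimension at least two. Goertsches, Nozawa and T\"oben~\cite{GNT} showed that its action is Cohen-Macaulay. They deduced a Chang-Skjelbred lemma: the equivariant cohomology of $M$ is determined by the union of the orbits of dimension at most two. We call this union the \emph{one-skeleton}. It consists of finitely many contact submanifolds, the \emph{edge manifolds}, which meet along closed Reeb orbits. Our main result, proven in Section~\ref{sec:main}, says that the one-skeleton also governs the positivity properties of the cohomology.

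\begin{thm*}
If every edge manifold of $M$ is Sasakian for the induced structure, then $H^\bullet(M,\F)$ has a Hodge decomposition for which $[d\alpha]$ satisfies the hard Lefschetz theorem and the Hodge-Riemann relations.
\end{thm*}

\noindent The same proof applies to a nontrivial Hamiltonian torus action on a compact connected symplectic manifold $(M,\omega)$. Here the one-skeleton is the union of the orbits of dimension at most one.

\begin{thm*}
Assume that some invariant compatible almost complex structure is integrable on every edge manifold. Then $H^\bullet(M)$ has a Hodge decomposition for which $[\omega]$ satisfies the hard Lefschetz theorem and the Hodge-Riemann relations.
\end{thm*}

\noindent See Theorem~\ref{thm:main} for a more general statement. It is not enough that the fixed point set be K\"ahler (Example~\ref{ex:Cho}).

\subsection{Isolated fixed points and the topology of the Reeb flow}
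Karshon asked whether a Hamiltonian circle action with isolated fixed points forces the hard Lefschetz property, and Tolman whether it forces the even Betti numbers to be unimodal (Problems~4.2 and~4.3 of~\cite{BIRS}). Cho and Kim proved the hard Lefschetz property when the moment map is constant on the fixed points of each index~\cite{CKself}, and for six-dimensional GKM manifolds with index increasing graph~\cite{CKgkm}. Unimodality is known in dimension eight (Cho-Kim~\cite{CK8}) and ten (Cho~\cite{Cho10}); see Luo~\cite{Luo} for earlier results on GKM manifolds of these dimensions. We answer both questions in all dimensions under a condition on the isotropy weights alone.

\begin{thm*}
Consider a Hamiltonian torus action with isolated fixed points on a compact connected symplectic manifold. If no four weights at the same fixed point are collinear, then the hard Lefschetz theorem and the Hodge-Riemann relations hold. In particular, the even Betti numbers are unimodal.
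\end{thm*}

\noindent Weights are counted with multiplicity. For comparison, the GKM condition forbids two collinear weights. Manifolds as in the theorem need not have an invariant K\"ahler structure (Tolman~\cite{Tolman}). The same is true of those in the next result (Woodward~\cite{Woodward}).

\begin{thm*}
Every compact connected multiplicity-free Hamiltonian manifold of a compact connected Lie group satisfies the hard Lefschetz theorem and the Hodge-Riemann relations.
\end{thm*}

If the closed Reeb orbits of a $K$-contact manifold are isolated, then by~\cite{GNT} there are $\dim H^\bullet(M,\F)$ of them, and this number is $n+1$ precisely for real cohomology spheres. In Section~\ref{sec:cons} we express the number through the topology of $M$ alone.

\begin{thm*}
If the closed Reeb orbits are isolated and no four weights at the same closed orbit are collinear, then
\[
\#\{\text{closed Reeb orbits}\}=\sum_{0\le 2k\le n}(n+1-2k)\,b_{2k}(M).
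\]
\end{thm*}

We do not settle the questions of Karshon and Tolman in full. A manifold with a circle action is its own edge manifold, and for general circle actions we prove the required positivity only up to dimension six.

\subsection{Twistor bundles}
Let $\mfa$ be the Lie algebra that acts (transversely) on $M$. To each $X\in\mfa\otimes\RR^3$ we attach a holomorphic vector bundle on $\CC P^1$, built from equivariant cohomology, and a Hermitian form on its space of sections. Positivity of this form at $X=0$ is equivalent to the Hodge-Riemann relations (Section~\ref{sec:twistor}). For a generic plane $\mfp\subset\mfa$ and large $X\in\mfp\otimes\RR^3$, the form localizes to the one-skeleton (Section~\ref{sec:main}), where it is positive (Section~\ref{sec:edges}). A maximum principle carries positivity from infinity to the origin (Section~\ref{sec:max}).

Several ingredients are borrowed. The passage from bundles on $\CC P^1$ to the Bogomolny equations is the twistor construction of Ward~\cite{Ward} and Hitchin~\cite{Hitchin}. Trivial bundles with a positive form are Simpson's polarized twistor structures~\cite{Simpson}, and Mathieu~\cite{Mathieu} studied the hard Lefschetz property through the action of a Borel subgroup of $\SL_2$. For K\"ahler manifolds, physicists know that the ground states of Witten's deformed complex~\cite{Witten} form a monopole over the space of mass parameters (Sonner-Tong~\cite{ST}, Cecotti-Gaiotto-Vafa~\cite{CGV}). What we add is that this structure can be defined without a complex structure, and that its positivity propagates from the one-skeleton.

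\section{$K$-contact and Hamiltonian manifolds}\label{sec:setting}

\subsection{Fundamentals}
Throughout, $M$ is compact and connected, and of one of the following two types.
\begin{itemize}
\item[(K)] $M$ is a $K$-contact manifold of dimension $2n+1$ with Reeb field $R$, and $T$ is the closure of the Reeb flow. Put $\mfa=\mft/\RR R$, $\omega=d\alpha$ and $\mu=\Phi-\ell$, where $\Phi$ is the contact moment map and $\ell\in\mft^*$ satisfies $\ell(R)=1$. Let $\Omega(M)$ be the complex of basic forms, and write $\int_M\sigma$ for the integral of $\alpha\wedge\sigma$.
\item[(H)] $(M,\omega)$ is a symplectic manifold of dimension $2n$ with a Hamiltonian action of a torus $T$ and moment map $\mu$. Put $\mfa=\mft$, and let $\Omega(M)$ be the complex of invariant forms.
\end{itemize}
In both cases $\mu\colon M\to\mfa^*$ satisfies $d\mu(\xi)=-\iota_\xi\omega$. We call $n$ the \emph{half-dimension} of $M$. Forms have complex coefficients, and $H_B(M)$ is the cohomology of $\Omega(M)$. In case (K), the word \emph{K\"ahler} will mean Sasakian with contact form $\alpha$. In case (H), it refers to an invariant complex structure compatible with $\omega$.

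For a subspace $\mfv\subset\mfa$, let $M^\mfv$ be the common zero set of the forms $\iota_\xi\omega$, $\xi\in\mfv$. Each component $K$ of $M^\mfv$ is a component of the fixed point set of a subtorus. (In case (K), if $Z\in\mft$ lifts $\xi\in\mfv$, then $\Phi(Z)$ is constant on $K$ and $Z-\Phi(Z)R$ vanishes there.) Hence $K$ is of the same type as $M$, see \cite[Section~9.3]{GNT}. We write $\nu_K$ for its normal bundle.

The components of $M^\mfa$ are the \emph{fixed components}. In case (K) they are the components of the union of the closed Reeb orbits. A fixed component is \emph{isolated} if its half-dimension is zero. The \emph{weights} $\gamma\in\mfa^*$ at a fixed component $F$ are those of $\nu_F$. We normalize them to be the equivariant Euler classes of the weight lines. Then the Hessian of $\mu(\xi)$ on the weight space of $\gamma$ has the sign of $\gamma(\xi)$.

\begin{defn}
An \emph{edge manifold} is a component of $M^{\ker\gamma}$, for some weight $\gamma$, which is not a fixed component.
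\end{defn}

\noindent The normal bundle of $F$ in an edge manifold is the sum of the weight bundles whose weights lie on one line.

\subsection{Equivariant cohomology}
Let $S$ be the ring of polynomial functions on $\mfa_\CC$. Let $A(M)$ be the cohomology of the Cartan complex $S\otimes\Omega(M)$, whose differential at $\lambda\in\mfa_\CC$ is $d-\iota_\lambda$. It contains the class $\tom=[\omega-\mu]$. In case (K), $A(M)$ is the equivariant basic cohomology, and it is naturally isomorphic to $H_T^\bullet(M;\CC)$ by \cite[Example~4.3]{GT}. We write $A(M)_\lambda$ for the quotient of $A(M)$ by the maximal ideal of $\lambda$, and $e(\cdot)$ for equivariant Euler classes.

\begin{prop}\label{prop:facts}
Let $\mfv\subset\mfa$ be a subspace.
\begin{enumerate}
\item $A(M)$ is a free $S$-module, $A(M)_0=H_B(M)$, and the pairing $\int_Mab$ is perfect.
\item Let $\lambda\in\mfa_\CC$, and assume that every weight vanishing at $\lambda$ vanishes on $\mfv$. Then for $a\in A(M)_\lambda$
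\[
\int_Ma=\sum_K\int_K\frac{a|_K}{e(\nu_K)},
\]
where $K$ runs over the components of $M^\mfv$.
\item Restriction to the fixed components identifies $A(M)$ with the set of $(a_F)\in\bigoplus_FA(F)$ such that $(a_F)_{F\subset N}\in A(N)$ for every edge manifold $N$.
\item Let $\xi\in\mfv$, let $K$ be a component of $M^\mfv$, and let $\nu_K^{\le0}\subset\nu_K$ be the sum of the weight bundles with $\gamma(\xi)\le0$. For every $x\in A(K)$ there is $a\in A(M)$ with $a|_K=e(\nu_K^{\le0})\,x$ which vanishes on every other component $K'$ of $M^\mfv$ with $\mu(\xi)|_{K'}\le\mu(\xi)|_K$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (H), statements (1)--(3) are classical \cite{Kirwan,AB,CS}. In case (K), freeness is \cite[Theorem~6.8]{GNT}, and (3) is \cite[Proposition~9.1]{GNT} together with excision. The formula in (2) for $\mfv=\mfa$ is the localization theorem of~\cite{GNT2}, and the general case follows by applying it to $M$ and to each $K$. The pairing is perfect because its determinant in a homogeneous basis is homogeneous, and nonzero at $0$ by Poincar\'e duality for $H_B(M)$ (see \cite[Section~7.2]{BG}).

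For (4), let $Z$ be the component of $M^{\RR\xi}$ containing $K$, and push $x$ forward to a class $x'\in A(Z)$. The function $\mu(\xi)$ is Morse-Bott with critical set $M^{\RR\xi}$. Each critical manifold is fixed by a subtorus which fixes no nonzero normal vector, so the Euler classes of the negative normal bundles are not zero divisors. As in~\cite{Kirwan}, it follows that $H_T^\bullet(M)$ surjects onto the equivariant cohomology of every regular sublevel set. Let $a$ be an extension of the product of $x'$ with the Thom class of the negative normal bundle of $Z$.
\end{proof}

If $K$ is a component of $M^\mfv$, then $A(K)$ arises by extension of scalars from the equivariant cohomology for $\mfa/\mfv$. We always use a homogeneous basis of $A(K)$ taken from the latter.

\subsection{Hodge actions}

\begin{defn}
A \emph{Hodge action} on $M$ is an action $(I_\theta)_{\theta\in\RR/2\pi\mathbb Z}$ on $A(M)$ by real graded $S$-algebra automorphisms which preserve $\tom$ and $\int_M$, such that $I_\pi=(-1)^{\deg}$. We put $I=I_{\pi/2}$ and
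\[
a^\dagger=(-1)^{d(d+1)/2}\,I\bar a\qquad\text{for $a$ of degree $d$.}
\]
\end{defn}

\noindent The model is the action by $e^{i(p-q)\theta}$ on classes of type $(p,q)$. The map $\dagger$ induces antilinear maps $A(M)_\lambda\to A(M)_{-\bar\lambda}$, and these satisfy
\begin{equation}\label{eq:dagger}
(ab)^\dagger=b^\dagger a^\dagger,\quad a^{\dagger\dagger}=(-1)^{\deg a}a,\quad \tom^\dagger=-\tom,\quad \int_Ma^\dagger=(-1)^n\overline{\int_Ma}.
\end{equation}

A class $a\in H_B^d(M)$ with $d\le n$ is \emph{primitive} if $\omega^{n-d+1}a=0$. The \emph{Hodge-Riemann relations} state that
\begin{equation}\label{eq:HR}
\int_M\omega^{n-d}\,a\,a^\dagger>0\qquad\text{for every primitive $a\ne0$ of degree $d\le n$.}
\end{equation}
They imply the hard Lefschetz theorem, because a class of degree $d$ killed by $\omega^{n-d}$ is primitive.

\section{The twistor bundle}\label{sec:twistor}

In this section and the next, $M$ is equipped with a Hodge action.

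\subsection{Definition}
For $u=(z_1,z_2)\in\CC^2$ put $ju=(-\bar z_2,\bar z_1)$. A \emph{triple} is a symmetric bilinear map $X\colon\CC^2\times\CC^2\to\mfa_\CC$ with $X(ju,jv)=-\overline{X(u,v)}$. Explicitly,
\[
X(u,u)=m\,z_1^2+2\varphi\,z_1z_2-\bar m\,z_2^2,\qquad m\in\mfa_\CC,\quad \varphi=\varphi(X)\in\mfa .
\]
Thus the triples form the space $\mfa\otimes\RR^3$, and $\SU(2)$ acts on them by rotations of $\RR^3$. For $\gamma\in\mfa^*$ we have $\gamma(X)\in\RR^3$, of norm $(|\gamma(m)|^2+\gamma(\varphi)^2)^{1/2}$.

Write elements of $\SL_2(\CC)$ as pairs of columns $g=(u,u')$, and put $jg=(ju,ju')$. Multiplying classes of degree $d$ by $t^{-d}$ defines algebra isomorphisms $\delta_t\colon A(M)_\lambda\to A(M)_{t^2\lambda}$.

\begin{defn}
The \emph{twistor bundle} $\E_X=\E_X(M)$ is the holomorphic vector bundle on $\CC P^1$ whose sections are the holomorphic maps $s(u,u')\in A(M)_{X(u,u)}$ satisfying
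\begin{equation}\label{eq:rules}
s(u,u'+cu)=e^{c\tom}s(u,u'),\qquad s(tu,t^{-1}u')=t^n\delta_t\,s(u,u').
\end{equation}
\end{defn}

\noindent The two rules are compatible since $\delta_t\tom=t^{-2}\tom$. Sections of $\E_X\otimes\cO(k)$ are obtained by replacing $t^n$ by $t^{n+k}$.

In a homogeneous basis of $A(M)$, a section is a vector-valued function, and \eqref{eq:rules} involves $X$ only through $X(u,u)$. We write $|s(g)|$ for the Euclidean norm in this basis. If $X$ varies in a bounded set, then by \eqref{eq:rules} and Montel's theorem, sections that are uniformly bounded on $\SU(2)$ form a normal family.

By Poincar\'e duality $t^n\delta_t$ has determinant one. The trace of multiplication by $\tom$ is a linear form $\tau$ on $\mfa_\CC$, so $e^{\tau(X(u,u'))}$ trivializes $\det\E_X$. Hence $\E_X$ has degree zero.

For global sections $s,s'$ put
\begin{equation}\label{eq:form}
\la s,s'\ra=\int_Ms(g)\,s'(jg)^\dagger .
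\end{equation}
Both factors lie in $A(M)_{X(u,u)}$. The right side is holomorphic in $g$, and by \eqref{eq:dagger} it is invariant under the two substitutions in \eqref{eq:rules}. So it is a holomorphic function on $\CC P^1$, that is, a constant. From \eqref{eq:dagger} and $s(-g)=(-1)^{n+\deg}s(g)$ we see that $\la\cdot,\cdot\ra$ is Hermitian.

\begin{defn}
A triple $X$ is \emph{polarized} (for $M$) if $\la\cdot,\cdot\ra$ is positive definite on $H^0(\E_X)$.
\end{defn}

\noindent This notion is invariant under rotations of $X$. It is also unaffected by adding a constant $\mu_0$ to $\mu$, which multiplies the sections by $e^{-\mu_0(X(u,u'))}$.

A section that vanishes somewhere has norm zero by \eqref{eq:form}. On the other hand $\dim H^0(\E_X)\ge\operatorname{rank}\E_X$ by the Riemann-Roch theorem. Therefore $X$ is polarized if and only if $\E_X$ has $\operatorname{rank}\E_X$ orthonormal sections, and in this case they trivialize $\E_X$. A trivial bundle on $\CC P^1$ stays trivial under small deformations, and its sections vary smoothly. Hence the polarized triples form an open set, over which the spaces $H^0(\E_X)$ form a smooth Hermitian vector bundle.

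\subsection{The origin}

\begin{lemma}\label{lem:origin}
The triple $X=0$ is polarized if and only if the Hodge-Riemann relations hold.
\end{lemma}

\begin{proof}
Let $a$ be primitive of degree $n-k$. If $z_1,z_1'$ are the first coordinates of $u,u'$, then
\[
s(u,u')=\sum_{r=0}^kz_1^{k-r}(z_1')^r\,\frac{\omega^ra}{r!}
\]
is a section of $\E_0$. Evaluating \eqref{eq:form} at $g=1$ gives $\la s,s\ra=\frac1{k!}\int_M\omega^kaa^\dagger$. This proves one implication.

Conversely, \eqref{eq:HR} yields the Lefschetz representation $\pi$ of $\SL_2(\CC)$ on $H_B(M)$, with $\pi\left(\begin{smallmatrix}1&c\\0&1\end{smallmatrix}\right)=e^{-c\omega}$ and $\pi\left(\begin{smallmatrix}t&0\\0&1/t\end{smallmatrix}\right)=t^{\deg-n}$. The sections $g\mapsto\pi(g)^{-1}b$, for $b\in H_B(M)$, trivialize $\E_0$. For $w=j1=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $a$ as above,
\begin{equation}\label{eq:star}
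\big(\pi(w)^{-1}\omega^ra\big)^\dagger=\frac{r!}{(k-r)!}\,\omega^{k-r}a^\dagger .
\end{equation}
So the Lefschetz decomposition is orthogonal for $\la\cdot,\cdot\ra$, and each summand is positive.
\end{proof}

\section{A maximum principle}\label{sec:max}

\begin{lemma}\label{lem:subharmonic}
Fix a triple $X_0$ and $\eta\in\mfa$, and suppose that $X=X_0+\eta\otimes v$ is polarized for all $v$ in an open set $U\subset\RR^3$. Fix $g\in\SU(2)$ and a coordinate of $s(g)$. Then the squared norm of this coordinate, regarded as a linear functional on $H^0(\E_X)$, is a subharmonic function of $v\in U$.
\end{lemma}

\begin{proof}
After a rotation we may assume $g=1$. Use coordinates $v=(m,\varphi)\in\CC\times\RR$, and let $V\to U$ be the Hermitian bundle with fibers $H^0(\E_X)$. The commuting vector fields
\[
D_1(u)=z_1\partial_\varphi-2z_2\partial_m,\qquad D_2(u)=2z_1\partial_{\bar m}+z_2\partial_\varphi
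\]
annihilate $X(u,u)$. So they map a smooth section $s$ of $V$ to a family of sections of $\E_X\otimes\cO(1)$. As $\E_X$ is trivial, there are unique operators $P_1,\ldots,P_4$ on the sections of $V$ with
\[
D_1s=z_1P_1s-z_2P_2s,\qquad D_2s=z_1P_3s+z_2P_4s .
\]
The coefficient of $z_1z_2$ in $D_1D_2=D_2D_1$ gives
\begin{equation}\label{eq:Bogomolny}
[P_1,P_4]=[P_2,P_3].
\end{equation}
Now apply $D_1(u)$ to \eqref{eq:form}. The matrix of $\int_Mab^\dagger$ in our basis is polynomial in $X(u,u)$, and $\overline{D_1(u)}=D_2(ju)$. Comparing the coefficients of $z_1$ and $z_2$, we get
\begin{equation}\label{eq:metric}
\begin{aligned}
\partial_\varphi\la s,s'\ra&=\la P_1s,s'\ra+\la s,P_4s'\ra,\\
2\partial_m\la s,s'\ra&=\la P_2s,s'\ra+\la s,P_3s'\ra .
\end{aligned}
\end{equation}
By conjugation, the first identity also holds with $P_1$ and $P_4$ interchanged. The second holds with $P_2$ and $P_3$ interchanged and $\partial_m$ replaced by $\partial_{\bar m}$.

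Let $\psi$ be the section of $V$ such that $\la s,\psi\ra$ is the chosen coordinate of $s(1)$. At $u=(1,0)$ we have $D_1=\partial_\varphi$ and $D_2=2\partial_{\bar m}$. Therefore $\partial_\varphi\la s,\psi\ra=\la P_1s,\psi\ra$ and $2\partial_{\bar m}\la s,\psi\ra=\la P_3s,\psi\ra$ for all $s$, which means that $P_4\psi=P_2\psi=0$. By \eqref{eq:Bogomolny}, $P_4P_1\psi+P_2P_3\psi=0$. Hence
\begin{align*}
(\partial_\varphi^2+4\partial_m\partial_{\bar m})\|\psi\|^2&=\partial_\varphi\la P_1\psi,\psi\ra+2\partial_m\la P_3\psi,\psi\ra\\
&=\|P_1\psi\|^2+\|P_3\psi\|^2\ge0 .\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:Hartogs}
Let $\mfp\subset\mfa$ be a two-dimensional subspace. If the set of triples in $\mfp\otimes\RR^3$ that are not polarized is bounded, then it is empty.
\end{prop}

\begin{proof}
Choose a basis $\xi,\eta$ of $\mfp$ and put $X(y,v)=\xi\otimes y+\eta\otimes v$. Let $G$ be the set of $y\in\RR^3$ such that $X(y,v)$ is polarized for all $v$. The triples that are not polarized form a compact set, so $G$ is open and nonempty. It remains to see that $G$ is closed.

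Let $y_l\in G$ converge to $y$. Choose an open ball $B\subset\RR^3$ such that $X(y',v)$ is polarized for all $y'$ whenever $v\notin B$. By compactness, the functionals of Lemma~\ref{lem:subharmonic} have norms bounded uniformly in $l$, in $g\in\SU(2)$ and in $v\in\partial B$. By the lemma, the same bound holds for $v\in B$. Thus for each $v\in B$, orthonormal bases of $H^0(\E_{X(y_l,v)})$ are uniformly bounded on $\SU(2)$. A subsequence converges to an orthonormal system of sections of $\E_{X(y,v)}$, whose cardinality is the rank. So $X(y,v)$ is polarized.
\end{proof}

\section{Positivity on edge manifolds}\label{sec:edges}

Let $N$ be an edge manifold. Dividing $\mfa$ by the kernel of its action on $N$, we assume in this section that $\mfa=\RR\xi$. We also write $n$ for the half-dimension of $N$.

\subsection{The K\"ahler case}
If $N$ is K\"ahler, then so are its fixed components $F$. Their Hodge decompositions define an action $I_\theta$ on $\bigoplus_FA(F)=\bigoplus_FS\otimes H_B(F)$.

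\begin{prop}\label{prop:Kahler}
If $N$ is K\"ahler, then $I_\theta$ restricts to a Hodge action on $N$, for which every triple is polarized.
\end{prop}

\begin{proof}
Let $I_\theta$, $\dagger$ and the Lefschetz representation $\pi$ act pointwise on $\Omega(N)$. For a triple $X$ and $g=(u,u')$ put
\[
\Psi_g=e^{-\mu(X(u,u'))}\pi(g)^{-1}.
\]
Then $\Psi_{(u,u'+cu)}=e^{c(\omega-\mu(X(u,u)))}\Psi_g$ and $\Psi_{(tu,u'/t)}=t^{n-\deg}\Psi_g$. Consequently
\[
Q(u)=\Psi_g^{-1}\,(d-\iota_{X(u,u)})\,\Psi_g
\]
is independent of $u'$, and is holomorphic and homogeneous of degree one in $u$. So it is linear in $u$.

By integrability $Q=Q'+Q''$, where $Q'$ raises $p-q$ by one and $Q''$ lowers it by one. From $Q(u)^2=0$ we see that $Q'(u)$ and $Q''(u)$ anticommute. Therefore
\[
Q'(u)Q''(v)+Q''(v)Q'(u)=\det(u,v)\,\Theta
\]
for an operator $\Theta$ that commutes with $I_\theta$.

By Weil's formula \cite[Proposition~1.2.31]{Huybrechts}, the right side of \eqref{eq:star} is the Hodge star of $\omega^r\bar a$ when $a$ is a primitive form. Thus the $L^2$-product is
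\begin{equation}\label{eq:L2}
(\sigma,\sigma')=\int_N\Psi_g\sigma\wedge(\Psi_{jg}\sigma')^\dagger
\end{equation}
for $g=1$. It is so for all $g$, because the right side is constant for the same reason as \eqref{eq:form}. For a form $\tau$ of degree $k$ we have
\[
(d-\iota_\lambda)\tau^\dagger=(-1)^{k+1}\big(I^{-1}(d-\iota_{-\bar\lambda})I\tau\big)^\dagger .
\]
Stokes' theorem and \eqref{eq:L2} now give
\[
Q(u)^*=-I^{-1}Q(ju)I=iQ'(ju)-iQ''(ju).
\]
Hence the Laplacian $Q(u)Q(u)^*+Q(u)^*Q(u)$ equals $-2i|u|^2\Theta$. Its kernel $\cH$ is independent of $u\neq0$ and invariant under $I_\theta$.

The operator $Q(1,0)$ is $d$ plus a term of order zero. By Hodge theory (in case (K), for transversely elliptic operators~\cite{EK}), $\Psi_g$ maps $\cH$ isomorphically onto the cohomology of $d-\iota_{X(u,u)}$. This cohomology is $A(N)_{X(u,u)}$, because $A(N)$ is free. So the sections $s_\sigma(g)=[\Psi_g\sigma]$, $\sigma\in\cH$, trivialize $\E_X(N)$.

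Elements of $\cH$ are killed by $Q'(u)$ and $Q''(u)$. Hence $\Psi_g\sigma$ restricts to a $\partial$-closed and $\bar\partial$-closed form on each $F$, and
\begin{equation}\label{eq:equiv}
I_\theta(s_\sigma|_F)=s_{I_\theta\sigma}|_F .
\end{equation}
Take for a moment $X(u,u)=z_1z_2\,\xi$, $u=(1,\zeta)$ and $u'=(0,1)$. The germs of the $s_\sigma$ at $\zeta=0$ generate $A(N)\otimes_S\CC\{\zeta\}$, so $I_\theta$ preserves this module by \eqref{eq:equiv}. Being graded, it preserves $A(N)$. It preserves $\tom$. It preserves $\int_N$ by localization, since the normal weight bundles of $F$ are (transversely) holomorphic. So it is a Hodge action. Setting $\zeta=0$ shows that it induces the usual action on $H_B(N)$.

For every $X$ we now have $I_\theta s_\sigma=s_{I_\theta\sigma}$. So \eqref{eq:L2} gives $\la s_\sigma,s_\sigma\ra=(\sigma,\sigma)>0$ for $\sigma\ne0$.
\end{proof}

\subsection{The case of isolated fixed components}
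Assume that all fixed components of $N$ are isolated. Then $A(N)$ lives in even degrees, and $I_\theta=\mathrm{id}$ is a Hodge action.

Let $P$ be the set of fixed components, $h=\mu(\xi)$, and $2k_p$ the index of $h$ at $p\in P$. The number $\epsilon_p=(\int_p1)/e(\nu_p)(\xi)$ has sign $(-1)^{k_p}$. Let $U_k\subset\RR^P$ consist of the values at $\xi$ of the real classes of degree $2k$. Then $U_0=\RR$, $h\in U_1$ and $U_jU_k\subset U_{j+k}$, and localization gives
\begin{equation}\label{eq:vanish}
\sum_p\epsilon_pf(p)=0\qquad\text{for }f\in U_{n-1}.
\end{equation}
Proposition~\ref{prop:facts}~(4) provides $\theta_p\in U_{k_p}$ which is nonzero at $p$ and vanishes at all other $q$ with $h(q)\le h(p)$. Since $h$ is perfect (\cite{Kirwan}, \cite[Proposition~6.10]{GNT}), the $\theta_p$ with $k_p\le k$ form a basis of $U_k$, and each of the indices $0$ and $2n$ occurs once.

\begin{lemma}\label{lem:explicit}
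Let $\beta>0$. The triple $X(u,u)=-\beta z_1z_2\,\xi$ is polarized if and only if for $0\le k\le n$
\begin{equation}\label{eq:explicit}
(-1)^k\sum_p\epsilon_pe^{-\beta h(p)}f(p)^2>0\quad\text{whenever $0\ne f\in U_k$ and $e^{-\beta h}f\in U_{n-k}$.}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:rules}, the restriction of a section to $P$ has the form
\[
e^{-\mu(X(u,u'))}\sum_{k=0}^ne^{-\beta h/2}f_k\,z_1^{n-k}z_2^k,\qquad f_k\in\CC^P .
\]
Conversely, such an expression defines a section wherever $z_1z_2\ne0$. Using the frames $((1,\zeta),(0,1))$, we see that it extends over $z_2=0$ if and only if $f_k\in U_k\otimes\CC$ for all $k$. Using $((\zeta,1),(-1,0))$, we see that it extends over $z_1=0$ if and only if $e^{-\beta h}f_k\in U_{n-k}\otimes\CC$ for all $k$. By localization, its squared norm is $\beta^{-n}\sum_k(-1)^k\sum_p\epsilon_pe^{-\beta h(p)}|f_k(p)|^2$.
\end{proof}

\begin{prop}\label{prop:low}
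If the fixed components of $N$ are isolated and $n\le3$, then every triple is polarized.
\end{prop}

\begin{proof}
Every nonzero triple is a rotation of one in Lemma~\ref{lem:explicit}. So we have to prove \eqref{eq:explicit} for $\beta>0$, and also \eqref{eq:HR}, which we call the case $\beta=0$. Replacing $\xi$ by $-\xi$ and $f$ by $e^{-\beta h}f$ exchanges $k$ and $n-k$, so we may assume $2k\le n$. For $k=0$ the sum in \eqref{eq:explicit} with $f=1$ is $\beta^n\int_Ne^{-\beta h}\omega^n/n!>0$, and the case $\beta=0$ is clear.

Let $k=1$ and $n=2$. The form $\sum_p\epsilon_pe^{-\beta h(p)}f(p)^2$ on $\RR^P$ has exactly two positive squares. If $\beta>0$, then $1$ and $e^{\beta h}$ are positive by the previous case. By \eqref{eq:vanish} they are orthogonal to each other and to $f$. So $f$ is negative. If $\beta=0$, then $1$ is isotropic and orthogonal to $U_1$. So the intersection form on $U_1/U_0$ has only one positive square, as required.

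There remains $k=1$, $n=3$, where we argue in the spirit of Brascamp-Lieb~\cite{BL}. Let $[a,b]=h(N)$, and consider on $U_1$ the forms
\[
B_t(f,f')=\sum_{h(p)<t}\epsilon_pf(p)f'(p).
\]
They vanish for $t\notin[a,b]$. We claim that $B_t$ has at most one positive square for $a<t<b$. Let $r$ be the number of $p$ below $t$ with $k_p=2$. On the space of all functions on $\{p\in P\mid h(p)<t\}$, the form has $1+r$ positive squares. The functions $\theta_p$ of these $r$ points, formed for $-h$, lie in $U_1$, are supported below $t$, and are linearly independent. By \eqref{eq:vanish} they span an isotropic subspace orthogonal to $U_1$. This proves the claim.

Put $D(t)=B_t(t-h,t-h)$. This is a $C^1$-function with $D''=2B_t(1,1)$ away from the critical values. Comparing Laplace transforms shows that $D/2$ is the density of the push-forward of the volume under $h$. Every level $t\in(a,b)$ contains regular points, so $D>0$ on $(a,b)$. Hence for $y\in U_1$
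\begin{equation}\label{eq:reverse}
B_t(y,y)\le B_t(y,t-h)^2/D(t).
\end{equation}

Let $f$ be as in \eqref{eq:explicit}, or, if $\beta=0$, let $f\in U_1$ represent a nonzero primitive class. Put $G(t)=B_t(f,t-h)$, so that $G'=B_t(f,1)$. In both cases the hypothesis on $f$ gives $\int_a^bGe^{-\beta t}dt=0$, and we have to show that
\[
J=\int_a^bB_t(f,f)\,e^{-\beta t}dt<0 .
\]
Define $c(t)$ by $c(t)D(t)e^{-\beta t}=2\int_a^tG(s)e^{-\beta s}ds$. Near each endpoint $D$ is a nonzero multiple of the squared distance to it, and $G$ is a multiple of the distance. So $c\in C^1[a,b]$. With $c_1=c'-\beta c$ we have $2G=c_1D+cD'$. Applying \eqref{eq:reverse} to $y=f-c(t)$ gives
\[
B_t(f,f)\le2cG'-\tfrac12c^2D''+\tfrac14c_1^2D .
\]
Since $G$, $D$ and $D'$ vanish at $a$ and $b$, integration by parts yields
\[
J\le\int_a^b\Big(-\tfrac34c_1^2D+\tfrac\beta2c^2D'\Big)e^{-\beta t}dt=-\int_a^b\Big(\tfrac34c_1^2+\beta cc_1+\tfrac12\beta^2c^2\Big)De^{-\beta t}dt .
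\]
The last bracket is a positive definite form in $(c_1,\beta c)$, so $J\le0$.

Suppose that $J=0$. Then $c$ is constant, $\beta c=0$, and $y=f-c$ satisfies $B_t(y,t-h)=B_t(y,y)=0$. So $y$ is in the radical of every $B_t$. If $y\ne0$, consider the lowest level on which $y$ is not identically zero. Expanding $y$ in the basis $\theta_p$, we see that on this level it is supported at points with $k_p\le1$. If $y(p)\ne0$ at such a point, then $B_t(y,\theta_p)\ne0$ for $t$ slightly above the level, a contradiction. Thus $f=c$, which contradicts the choice of $f$.
\end{proof}

\section{From the one-skeleton to the whole manifold}\label{sec:main}

\subsection{Statement}
We return to a general $M$ of type (K) or (H), and assume $M\ne M^\mfa$.

\begin{defn}\label{def:admissible}
We call $M$ \emph{admissible} if every edge manifold
\begin{itemize}
\item[(a)] is equipped with a K\"ahler structure, or
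\item[(b)] has half-dimension at most three and only isolated fixed components,
\end{itemize}
and if, for every fixed component $F$, the edge manifolds of type (a) through $F$ all induce the same Hodge decomposition of $H_B(F)$.
\end{defn}

Let $M$ be admissible. The Hodge decompositions of the fixed components define an action $I_\theta$ on $\bigoplus_FA(F)$. It preserves $A(N)$ for every edge manifold $N$: by Proposition~\ref{prop:Kahler} in case (a), and trivially in case (b). So it preserves $A(M)$ by Proposition~\ref{prop:facts}~(3). The class $e(\nu_F)$ is the product of the normal Euler classes of $F$ in the edge manifolds through $F$, and is therefore invariant. By localization, $I_\theta$ is a Hodge action on $M$.

The eigenspaces of $I_\theta$ give a multiplicative Hodge decomposition
\[
H_B^d(M)=\bigoplus_{p+q=d}H^{p,q},\qquad\overline{H^{p,q}}=H^{q,p},\qquad[\omega]\in H^{1,1}.
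\]

\begin{thm}\label{thm:main}
If $M$ is admissible, then $H_B(M)$ satisfies the Hodge-Riemann relations \eqref{eq:HR}, and hence the hard Lefschetz theorem.
\end{thm}

\noindent This contains the first two theorems of the introduction. The remaining step of the proof is the following.

\begin{prop}\label{prop:infinity}
Let $M$ be admissible. Let $\mfp\subset\mfa$ be a plane on which no weight vanishes, and on which any two linearly independent weights remain independent. Then all sufficiently large triples in $\mfp\otimes\RR^3$ are polarized.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If all weights are collinear, then $M$ is an edge manifold, and $X=0$ is polarized by Proposition~\ref{prop:Kahler} or~\ref{prop:low}. Otherwise a generic plane $\mfp$ satisfies the assumption of Proposition~\ref{prop:infinity}, and $X=0$ is polarized by Proposition~\ref{prop:Hartogs}. In both cases Lemma~\ref{lem:origin} concludes the proof.
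\end{proof}

\subsection{Proof of Proposition~\ref{prop:infinity}}
Suppose that there are $X_l\in\mfp\otimes\RR^3$ with $|X_l|\to\infty$, and nonzero sections $s_l$ of $\E_{X_l}$ with $\la s_l,s_l\ra\le0$. We will pass to subsequences without comment.

\subsubsection{The limiting strata}
Let $X_l/|X_l|\to X_\infty$. By the assumption on $\mfp$, the weights that annihilate $X_\infty$ are collinear. Let $\gamma_0$ be one of them, or $\gamma_0=0$ if there is none. Then $Y_l=\gamma_0(X_l)\in\RR^3$ satisfies $|Y_l|=o(|X_l|)$. The letter $N$ will denote components of $M^{\ker\gamma_0}$. Each of them is an edge manifold or a fixed component. There are two cases.
\begin{itemize}
\item[(I)] $Y_l$ converges. In this case we call the manifolds $N$ the \emph{strata}.
\item[(II)] $|Y_l|\to\infty$ and $Y_l/|Y_l|\to Y_\infty$. In this case the \emph{strata} are the fixed components.
\end{itemize}

In each stratum $K$ choose a fixed component. Let $\mu_K$ be the value of $\mu$ there, $\Delta_K$ the list of weights of $\nu_K$ there, and $c_K=|\Delta_K|$. For $\gamma\in\Delta_K$ we have $|\gamma(X_l)|\to\infty$, and we may assume that $\gamma(X_l)/|\gamma(X_l)|$ converges to a unit vector $Y_\gamma\in\RR^3$. Put $r_K=\prod_{\gamma\in\Delta_K}|\gamma(X_l)|$, which depends on $l$. In our basis of $A(K)$,
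\begin{equation}\label{eq:Euler}
r_K^{-1}\,e(\nu_K)\big(X_l(u,u)\big)\longrightarrow E_K(u):=\prod_{\gamma\in\Delta_K}Y_\gamma(u,u).
\end{equation}
Indeed, in case (I) the coefficient of $1$ in $e(\nu_K)$ is congruent to $\prod\gamma$ modulo $\gamma_0$, and all other coefficients have degree less than $c_K$. In case (II) the Euler class of each weight bundle is a monic polynomial in its weight. The same argument applies to any sum of weight bundles in $\nu_K$.

Form the twistor bundles of $K$ with the moment map $\mu-\mu_K$. Then $\E_{X_l}(K)$ depends only on $Y_l$ in case (I), and is independent of $l$ in case (II). So it converges to a twistor bundle $\E^K$ of $K$. The Hermitian form on $H^0(\E^K)$ is positive definite. For edge manifolds this is Section~\ref{sec:edges}. For fixed components it follows from Lemma~\ref{lem:origin} and classical (transverse) Hodge theory.

Define sections $s_l^K$ of $\E_{X_l}(K)\otimes\cO(c_K)$ by
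\begin{equation}\label{eq:normalize}
s_l(u,u')|_K=e^{-\mu_K(X_l(u,u'))}\,r_K^{1/2}\,s_l^K(u,u').
\end{equation}
For large $l$ they are not all zero, by Proposition~\ref{prop:facts}~(1) and~(2) at a generic $u$. Rescale $s_l$ so that the maximum of $|s_l^K(g)|$ over all $K$ and all $g\in\SU(2)$ is $1$. Then $s_l^K$ converges to a section $s^K$ of $\E^K\otimes\cO(c_K)$, and the $s^K$ are not all zero.

\subsubsection{Divisibility of the limit}
For a unit vector $Y\in\RR^3$, the quadratic form $Y(u,u)$ has two simple zeros in $\CC P^1$. At exactly one of them $Y(u,ju)>0$. Let $z_Y$ be a linear form of norm one vanishing there. Rotating to $Y(u,u)=2z_1z_2$, for which $z_Y=z_2$, we find
\begin{equation}\label{eq:factor}
z_Y(u)\,\overline{z_Y(ju)}=\tfrac12Y(u,u).
\end{equation}

\begin{lemma}\label{lem:divisible}
For every stratum $K$ there is a section $t^K$ of $\E^K$ with $s^K=t^K\prod_{\gamma\in\Delta_K}z_{Y_\gamma}$.
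\end{lemma}

\begin{proof}
It suffices to check divisibility at an arbitrary point of $\CC P^1$, which after a rotation is $[1:0]$. Use the frames $u=(1,\zeta)$, $u'=(0,1)$, so that $X(u,u')=\varphi(X)$ at $\zeta=0$. Let $E_K^+$ and $r_K^+$ be defined like $E_K$ and $r_K$, using only the $\gamma\in\Delta_K$ with $\varphi(Y_\gamma)>0$. We must show that $s^K/E_K^+$ is holomorphic at $\zeta=0$. As the pairing on $K$ is perfect, it is enough to prove this for
\begin{equation}\label{eq:test}
\frac1{E_K^+(u)}\int_Ks^K(u,u')\,x ,
\end{equation}
where $x$ is any element of our basis of $A(K)$.

Put $\xi=\varphi(X_\infty)\in\ker\gamma_0$. Choose a circle $|\zeta|=\rho$ on which no $Y_\gamma(u,u)$ vanishes. Take it so small that for any two fixed components $F,F'$ the function $(\mu(F')-\mu(F))(X_\infty(u,u'))$ has positive real part on the circle whenever it is positive at $\zeta=0$. In case (II) we require the same of $\pm Y_\infty(u,u')$.

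For any $a\in A(M)$ the function
\[
f_l(\zeta)=e^{\mu_K(X_l(u,u'))}\,r_K^{-1/2}r_K^+\int_Ms_l(u,u')\,a
\]
is entire. On the circle, localization and \eqref{eq:normalize} give
\begin{equation}\label{eq:sum}
f_l=\sum_{K'}e^{-(\mu_{K'}-\mu_K)(X_l(u,u'))}\Big(\frac{r_{K'}}{r_K}\Big)^{1/2}r_K^+\int_{K'}\frac{s_l^{K'}\,a|_{K'}}{e(\nu_{K'})}.
\end{equation}
Apart from the exponential, each term grows at most polynomially in $|X_l|$. We will choose $a$ so that $f_l$ converges uniformly on the circle to \eqref{eq:test}. Then \eqref{eq:test} extends holomorphically over the disc, as desired.

In case (I), apply Proposition~\ref{prop:facts}~(4) to $\mfv=\ker\gamma_0$, $\xi$, $K$ and $x$. By \eqref{eq:Euler}, the term $K'=K$ of \eqref{eq:sum} converges to \eqref{eq:test}. Any other nonzero term has $\mu_{K'}(\xi)>\mu_K(\xi)$, and so decays exponentially in $|X_l|$.

In case (II), let $N$ be the component of $M^{\ker\gamma_0}$ containing $K$. We use Proposition~\ref{prop:facts}~(4) twice. First apply it to the action of $\mfa/\ker\gamma_0$ on $N$, its fixed component $K$, the class $x$, and the element on which $\gamma_0$ takes the value $\varphi(Y_\infty)$. This gives $x'\in A(N)$, whose restrictions to the fixed components are polynomials in $\gamma_0$. Then apply it to $M$, $\mfv=\ker\gamma_0$, $\xi$, $N$ and $x'$ to get $a$.

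Again the term $K'=K$ converges to \eqref{eq:test}, and the terms with $K'\not\subset N$ decay exponentially in $|X_l|$. Consider a nonzero term with $K'\subset N$ and $K'\ne K$. Then $\mu_{K'}-\mu_K=\kappa\gamma_0$ with $\kappa\,\varphi(Y_\infty)>0$, so the exponential factor decays exponentially in $|Y_l|$. Moreover
\[
\frac{a|_{K'}}{e(\nu_{K'})}=\frac{x'|_{K'}}{e(\nu_N^{>0})|_{K'}\;e(\nu_{K'\subset N})},
\]
where $\nu_N^{>0}$ is the complement of $\nu_N^{\le0}$ in $\nu_N$. The weights of $\nu_N$ at $K$ and at $K'$ agree modulo $\gamma_0$, and $|Y_l|=o(|X_l|)$. Hence their contributions to $r_{K'}/r_K$ and to $r_K^+/e(\nu_N^{>0})$ stay bounded. All remaining factors grow at most polynomially in $|Y_l|$. So this term also tends to zero.
\end{proof}

\subsubsection{Conclusion}
Evaluate \eqref{eq:form} by localization at a frame $g=(u,u')$ with $E_K(u)\ne0$ for all $K$. The exponentials in \eqref{eq:normalize} cancel, since $\overline{X_l(ju,ju')}=-X_l(u,u')$. By \eqref{eq:Euler}, Lemma~\ref{lem:divisible} and \eqref{eq:factor},
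\[
\la s_l,s_l\ra=\sum_K\int_K\frac{r_K\,s_l^K(g)\,s_l^K(jg)^\dagger}{e(\nu_K)}\ \longrightarrow\ \sum_K2^{-c_K}\la t^K,t^K\ra>0 .
\]
This contradicts $\la s_l,s_l\ra\le0$ and proves Proposition~\ref{prop:infinity}. \qed

\begin{rem}\label{rem:reduction}
If all fixed components are isolated, then conditions (a) and (b) were used only to know that every triple is polarized on every edge manifold. So the Hodge-Riemann relations hold on $M$ as soon as each edge manifold satisfies \eqref{eq:HR} and the inequalities \eqref{eq:explicit} for all $\beta>0$. We do not know whether these hold for every circle action with isolated fixed points when $n\ge4$.
\end{rem}

\section{Implications for isolated fixed points and the Reeb flow}\label{sec:cons}

\begin{thm}\label{thm:isolated}
Let $M$ be of type \textup{(K)} or \textup{(H)} with isolated fixed components. Assume that no four weights at the same fixed component are collinear. Then $H_B(M)$ satisfies the hard Lefschetz theorem, and $(-1)^k\int_M\omega^{n-2k}a^2>0$ for every nonzero real primitive class $a$ of degree $2k$. In particular,
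\[
\dim H_B^0(M)\le\dim H_B^2(M)\le\cdots\le\dim H_B^{2\lfloor n/2\rfloor}(M).
\]
\end{thm}

\begin{proof}
The half-dimension of an edge manifold is the number of weights on one line at any of its fixed components. So every edge manifold is of type (b), and Theorem~\ref{thm:main} applies with the trivial Hodge action.
\end{proof}

\begin{cor}\label{cor:count}
Let $(M,\alpha,g)$ be a compact connected $K$-contact $(2n+1)$-manifold with isolated closed Reeb orbits. Assume that $M$ is admissible, for example that no four weights at the same closed orbit are collinear. Then the ordinary Betti numbers $b_d(M)$ vanish for odd $d\le n$, and the number of closed Reeb orbits is
\[
\sum_{0\le2k\le n}(n+1-2k)\,b_{2k}(M).
\]
\end{cor}

\begin{proof}
By Theorems~7.4 and~7.11 of~\cite{GNT}, $H_B(M)$ vanishes in odd degrees and its dimension is the number of closed orbits. The Gysin sequence therefore consists of the exact sequences
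\[
0\to H^{2k+1}(M;\CC)\to H_B^{2k}(M)\xrightarrow{\ \omega\ }H_B^{2k+2}(M)\to H^{2k+2}(M;\CC)\to0 .
\]
By Theorem~\ref{thm:main} the middle map is injective for $2k+1\le n$. This proves the first claim, and shows that for $2k\le n$ the primitive part of $H_B^{2k}(M)$ has dimension $b_{2k}(M)$. In the Lefschetz decomposition this primitive part occurs $n+1-2k$ times.
\end{proof}

\noindent In particular, among such $K$-contact manifolds the number of closed Reeb orbits is a homotopy invariant.

\section{Examples}

\subsection{Multiplicity-free manifolds}
A Hamiltonian action of a compact connected Lie group $G$ on a compact connected symplectic manifold $M$ is \emph{multiplicity-free} if every fiber of its moment map $\mu_G$ lies in a single orbit.

\begin{thm}\label{thm:mf}
If $M$ is multiplicity-free, then the conclusions of Theorem~\ref{thm:isolated} hold for $H^\bullet(M)$.
\end{thm}

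\begin{proof}
Let $T\subset G$ be a maximal torus, $T'\subset T$ a subtorus, $Z$ its centralizer in $G$, and $N$ a component of $M^{T'}$. The group $Z$ is connected and so acts on $N$. The map $\mu_G|_N$ takes values in $(\mathfrak g^*)^{T'}\cong\mathfrak z^*$, and its component along $T'$ is constant. So its image lies in an affine space of dimension $\dim Z/T'$.

The fiber of $\mu_G|_N$ through $x$ lies in $(Gx)^{T'}$. Each component of this compact manifold is a $Z$-orbit, since its tangent space at $y$ is $(\mathfrak g\cdot y)^{T'}=\mathfrak z\cdot y$. So the fibers also have dimension at most $\dim Z/T'$, and
\[
\dim N\le2\dim Z/T' .
\]
For $T'=T$ this shows that the $T$-fixed points are isolated. If $T'$ has codimension one, then $Z/T'$ is a compact group of rank one, so $\dim N\le6$. Thus Theorem~\ref{thm:isolated} applies to the $T$-action.
\end{proof}

\subsection{The fixed point set does not suffice}
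The following construction is of the kind used by Cho~\cite{ChoHL}. It shows that the one-skeleton in our results cannot be replaced by the fixed point set.

\begin{ex}\label{ex:Cho}
On $\RR^4/\mathbb Z^4$ consider the forms
\[
\omega_1=dx_1\wedge dx_2+dx_3\wedge dx_4,\qquad\omega_2=dx_1\wedge dx_3+dx_4\wedge dx_2 .
\]
Let $\vartheta$ be a connection form with curvature $\omega_2$ on a circle bundle $P$. Since $(\omega_1+t\omega_2)^2=(1+t^2)\omega_1^2$, the form $\omega_1+d(t\vartheta)$ is symplectic on $P\times[-1,1]$. Collapsing the circles in the boundary gives a closed Hamiltonian $S^1$-manifold $(M,\omega)$ of dimension six, whose fixed point set consists of two flat K\"ahler tori. The class $x=[d(t\vartheta)]$ restricts to $\pm[\omega_2]$ on these two sections and satisfies $x^2=[\omega_2]^2=[\omega_1]^2$. Hence $[\omega]=[\omega_1]+x$ annihilates the nonzero class $[\omega_1]-x$, and the hard Lefschetz theorem fails.
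\end{ex}

\begin{thebibliography}{99}

\bibitem{AB}
Atiyah, M.F., Bott, R.: The moment map and equivariant cohomology. Topology~{\bf 23}, 1--28 (1984)

\bibitem{BG}
Boyer, C.P., Galicki, K.: Sasakian Geometry. Oxford University Press, Oxford (2008)

\bibitem{BL}
Brascamp, H.J., Lieb, E.H.: On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation. J.~Funct.~Anal.~{\bf 22}, 366--389 (1976)

\bibitem{CDMY}
Cappelletti-Montano, B., De Nicola, A., Marrero, J.C., Yudin, I.: Examples of compact $K$-contact manifolds with no Sasakian metric. \texttt{arXiv:1311.3270}

\bibitem{CGV}
Cecotti, S., Gaiotto, D., Vafa, C.: $tt^*$ geometry in 3 and 4 dimensions. J.~High Energy Phys.~{\bf 05}, 055 (2014)

\bibitem{CS}
Chang, T., Skjelbred, T.: The topological Schur lemma and related results. Ann.~of Math.~(2)~{\bf 100}, 307--321 (1974)

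\bibitem{ChoHL}
Cho, Y.: Hard Lefschetz property of symplectic structures on compact K\"ahler manifolds. \texttt{arXiv:1403.1418}

\bibitem{Cho10}
Cho, Y.: Unimodality of Betti numbers for Hamiltonian circle actions in dimension ten. Preprint (2026), \texttt{arXiv:2611.38693}

\bibitem{CK8}
Cho, Y., Kim, M.K.: Unimodality of the Betti numbers for Hamiltonian circle action with isolated fixed points. \texttt{arXiv:1309.1322}

\bibitem{CKgkm}
Cho, Y., Kim, M.K.: Hard Lefschetz property for Hamiltonian torus actions on 6-dimensional GKM manifolds. \texttt{arXiv:1310.8405}

\bibitem{CKself}
Cho, Y., Kim, M.K.: Hamiltonian circle action with self-indexing moment map. \texttt{arXiv:1312.6512}

\bibitem{EK}
El Kacimi-Alaoui, A.: Op\'erateurs transversalement elliptiques sur un feuilletage riemannien et applications. Compositio Math.~{\bf 73}, 57--106 (1990)

\bibitem{GNT}
Goertsches, O., Nozawa, H., T\"oben, D.: Equivariant cohomology of $K$-contact manifolds. Math.~Ann.~{\bf 354}, 1555--1582 (2012). Numbering as in \texttt{arXiv:1102.4476}

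\bibitem{GNT2}
Goertsches, O., Nozawa, H., T\"oben, D.: Localization of Chern-Simons type invariants of Riemannian foliations. Israel J.~Math.~{\bf 222}, 867--920 (2017)

\bibitem{GT}
Goertsches, O., T\"oben, D.: Equivariant basic cohomology of Riemannian foliations. \texttt{arXiv:1004.1043}

\bibitem{Hitchin}
Hitchin, N.J.: Monopoles and geodesics. Comm.~Math.~Phys.~{\bf 83}, 579--602 (1982)

\bibitem{Huybrechts}
Huybrechts, D.: Complex Geometry. An Introduction. Springer-Verlag, Berlin (2005)

\bibitem{BIRS}
Jeffrey, L., Holm, T., Karshon, Y., Lerman, E., Meinrenken, E.: Moment maps in various geometries. Workshop report, Banff International Research Station (2005)

\bibitem{Kirwan}
Kirwan, F.: Cohomology of quotients in symplectic and algebraic geometry. Mathematical Notes,~31. Princeton University Press, Princeton (1984)

\bibitem{Luo}
Luo, S.: On graph cohomology and Betti numbers of Hamiltonian GKM manifolds. \texttt{arXiv:1206.6111}

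\bibitem{Mathieu}
Mathieu, O.: Harmonic cohomology classes of symplectic manifolds. Comment.~Math.~Helv.~{\bf 70}, 1--9 (1995)

\bibitem{Simpson}
Simpson, C.: Mixed twistor structures. \texttt{arXiv:alg-geom/9705006}

\bibitem{ST}
Sonner, J., Tong, D.: Berry phase and supersymmetry. J.~High Energy Phys.~{\bf 01}, 063 (2009)

\bibitem{Tolman}
Tolman, S.: Examples of non-K\"ahler Hamiltonian torus actions. Invent.~Math.~{\bf 131}, 299--310 (1998)

\bibitem{Ward}
Ward, R.S.: On self-dual gauge fields. Phys.~Lett.~A~{\bf 61}, 81--82 (1977)

\bibitem{Witten}
Witten, E.: Supersymmetry and Morse theory. J.~Differential Geom.~{\bf 17}, 661--692 (1982)

\bibitem{Woodward}
Woodward, C.: Multiplicity-free Hamiltonian actions need not be K\"ahler. Invent.~Math.~{\bf 131}, 311--319 (1998)

\end{thebibliography}
\end{document}
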